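\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\SP}{\#\mathrm{P}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Reg}{Reg}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title[The period length of $\sqrt D$ is $\SP$-hard]{The Period Length of the Continued Fraction of a Square Root is $\SP$-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11Y65, 68Q17; Secondary 11A55, 11E16}
\keywords{continued fractions, period length, indefinite binary quadratic forms, counting complexity}

\begin{abstract}
Let $\ell(D)$ be the length of the period of the continued fraction of $\sqrt D$. It is the discrete counterpart of the regulator of $\Z[\sqrt D]$, which can be computed in quantum polynomial time.

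We prove that computing $\ell(D)$, for $D$ written in binary, is polynomial-time equivalent to counting the satisfying assignments of a Boolean formula. For fixed $m$, the residue of $\ell(D)$ modulo $m$ can be computed in quantum polynomial time if $m$ divides $4$, and is $\NP$-hard under randomized reductions otherwise. Computing the $n$-th partial quotient of $\sqrt D$ is $\SP$-hard, and deciding whether a given number occurs as a partial quotient is $\NP$-complete.

As an application of the construction, we show that the minimum of an indefinite binary quadratic form is $\NP$-hard to approximate within a fixed power of the discriminant.
\end{abstract}

\maketitle

\section{Introduction}

The continued fraction of $\sqrt D$, for a positive non-square integer $D$, is among the oldest objects of computational number theory (see \cite{Len02} and \cite{JW09} for its history). It is periodic, and the length $\ell(D)$ of the period has been studied in the worst case \cite{SSW76,Coh77}, on average \cite{BGM24} and numerically \cite{Wil81}. One has $\ell(D)=O(\sqrt D\log D)$, and this is sharp up to logarithmic factors \cite{Coh77}. Hence finding $\ell(D)$ by running through the period takes time exponential in the length of $D$.

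\medskip

A good deal can be learned without running through the period. Shanks' infrastructure method \cite{Sha72,Len82} jumps in polynomial time to any prescribed logarithmic distance from the beginning of the expansion. The logarithmic length of the whole period is the regulator of $\Z[\sqrt D]$, and Hallgren \cite{Hal07} computes it in quantum polynomial time. This gives $\ell(D)$ up to a factor $O(\log D)$. The parity of $\ell(D)$ expresses the solvability of $x^2-Dy^2=-1$, which is in $\NP\cap\mathrm{coNP}$ by a theorem of Lagarias \cite{Lag80b}. None of these methods tells how many partial quotients a jump has skipped. To our knowledge, neither an efficient algorithm, classical or quantum, nor an $\NP$-hardness result was known for the exact value of $\ell(D)$.

\medskip

In this paper we determine the complexity of $\ell$. From a Boolean formula with exactly $N$ satisfying assignments we construct, in deterministic polynomial time, two integers $D,D'$ such that
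$$\ell(D')-\ell(D)=4N$$
(see Theorem \ref{thm:main}). Thus $\ell$ is $\SP$-hard, and it can conversely be computed with a $\SP$ oracle. The factor $4$ has a reason: $\ell(D)\bmod 4$ is computable in quantum polynomial time (Theorem \ref{thm:mod}). We also show that the $n$-th partial quotient of $\sqrt D$ is $\SP$-hard to compute (Theorem \ref{thm:nth}). So jumping by a prescribed number of steps is hard, although jumping by a prescribed distance is easy.

\medskip

As an application, we consider in Section \ref{sect:min} the least value of $|F(x,y)|$ at nonzero integer points, where $F$ is an integral binary quadratic form. For definite forms, Gauss reduction finds it in polynomial time \cite{Lag80a}. We prove that for indefinite forms it is $\NP$-hard to approximate within a fixed power of the discriminant.

\medskip

Let us say where our tools come from. Multiplication of a continued fraction by an integer by means of triangular matrices is classical; see Hall \cite{Hall47} and Raney \cite{Ran73}, and Cohen \cite{Coh74} and Cusick \cite{Cus78} for its effect on period lengths. Square roots with a prescribed symmetric part of the period go back to Euler and Muir (see \cite{Per54,Fri88}). Representing truth assignments by residues modulo small primes is due to Stockmeyer and Meyer \cite{SM73}. Glivick\'y and Pudl\'ak \cite{GP17} code a sequence by choosing partial quotients so that the convergents have prescribed residues, and Nguyen and Pak \cite{NP17} prescribe convergents to prove $\NP$-hardness of short Presburger sentences. In those two papers the coding continued fraction is built term by term. Here only twelve partial quotients are chosen, and their repetition produces an exponentially long sequence of residues. The closest earlier hardness result that we know is that of Manders and Adleman \cite{MA78}: solvability of $ax^2+by=c$ in natural numbers is $\NP$-complete.

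\section{Preliminaries}

\subsection{Complexity}
All integers in inputs are written in binary. We write $x\bmod f$ for the least non-negative residue, and a fraction in a congruence stands for multiplication by an inverse.

A \emph{formula} is a non-empty conjunction of clauses, each with one, two or three literals. The number of satisfying assignments of $\varphi$ is denoted by $\#\varphi$. A function is \emph{$\SP$-hard} if $\#\varphi$, and therefore every function in $\SP$ \cite{Val79}, can be computed in deterministic polynomial time using it as an oracle. We use the following results.

\begin{itemize}
\item[(C1)] If a set of pairs $(x,y)$, with the length of $y$ polynomial in that of $x$, is in $\NP$, then the number of $y$ paired with a given $x$ is computable in $\FP^{\SP}$ \cite{TW92}.
\item[(C2)] Distinguishing $\#\varphi=0$ from $\#\varphi=1$ is $\NP$-hard under randomized reductions \cite{VV86}.
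\item[(C3)] For some $0<\eta<1$, it is $\NP$-hard to distinguish satisfiable formulas from those in which every assignment satisfies at most a fraction $1-\eta$ of the clauses \cite{ALMSS98}.
\item[(C4)] The set of quadratic equations in two unknowns with integer coefficients that have an integer solution is in $\NP$ \cite[Theorem 1.2]{Lag06}.
\end{itemize}

\subsection{Continued fractions of square roots}
Put
$$A(a)=\mat a110,\qquad A(a_1,\ldots,a_t)=A(a_1)\cdots A(a_t),\qquad J=A(0).$$
Matrices act on real numbers by fractional linear maps. If $\xi=[a_0;a_1,\ldots]$ has convergents $p_j/q_j$ and complete quotients $\xi_j=[a_j;a_{j+1},\ldots]$, then
$$A(a_0,\ldots,a_j)=\mat{p_j}{p_{j-1}}{q_j}{q_{j-1}},\qquad \xi=A(a_0,\ldots,a_j)\,\xi_{j+1},$$
for $j\geq-1$, where $p_{-1}=q_{-2}=1$ and $p_{-2}=q_{-1}=0$. Direct multiplication gives
\begin{equation}\label{eq:zero}
A(x,0,z)=A(x+z)
\end{equation}
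and, for any modulus $f$,
\begin{equation}\label{eq:diag}
A(x,z,x)=\mat{x^2z+2x}{xz+1}{xz+1}{z}\equiv\diag(x,z)\quad\text{if } xz\equiv-1\pmod f.
\end{equation}

Let $D$ be a positive non-square. We write $\sqrt D=[e_0;e_1,\ldots]$, or $e_n(D)$ if $D$ needs to be shown. The sequence $e_1,e_2,\ldots$ is periodic, and $\ell=\ell(D)$ is its least period. The complete quotients are $\theta_n=(P_n+\sqrt D)/Q_n$ with integers $P_n,Q_n$ such that $Q_n\mid D-P_n^2$, $0\leq P_n<\sqrt D$ and $0<Q_n<2\sqrt D$. A quadratic irrational is \emph{reduced} if it exceeds $1$ and its conjugate lies in $(-1,0)$. The following facts are classical \cite{Per54,JW09}.

\begin{itemize}
\item[(F1)] The numbers $\theta_1,\ldots,\theta_\ell$ are distinct, and they are all the reduced numbers in the $GL_2(\Z)$-orbit of $\sqrt D$.
\item[(F2)] The positive solutions of $x^2-Dy^2=\pm1$ are the pairs $(p_{k\ell-1},q_{k\ell-1})$, $k\geq1$, formed from the convergents of $\sqrt D$.
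\end{itemize}

\begin{prop}\label{prop:NP}
The set of triples $(D,P,Q)$ with $(P+\sqrt D)/Q\in\{\theta_1,\ldots,\theta_{\ell(D)}\}$ is in $\NP$.
\end{prop}

\begin{proof}
We check in polynomial time that $Q\mid D-P^2$ and that $\theta=(P+\sqrt D)/Q$ is reduced. The form $F=Qx^2-2Pxy+\frac{P^2-D}{Q}y^2$ has discriminant $4D$, and $F(\theta,1)=0$. An integral form of discriminant $4D$ is determined up to sign by one of its roots. Hence $\theta$ is in the orbit of $\sqrt D$ if and only if $F$ is $GL_2(\Z)$-equivalent to $\pm(x^2-Dy^2)$, that is, if and only if $F$ represents $1$ or $-1$. Now use (F1) and (C4).
\end{proof}

\subsection{Multiplying a continued fraction by an integer}
We need an exact version of the classical procedure, so we give the proofs. Fix an integer $f\geq2$. A \emph{state} is an integer matrix
$$H=\mat g{-y}0h\quad\text{with } g,h>0,\quad gh=f,\quad 0\leq y<h.$$
For a state $H$ and an integer $a\geq f$, the positive rational number $(ga-y)/h$ has exactly one expansion
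$$\frac{ga-y}{h}=[b;c_1,\ldots,c_t]\quad\text{with } t\geq0\text{ even}.$$
We call $B=(b,c_1,\ldots,c_t)$ the \emph{block} of $H$ and $a$, with \emph{head} $b$ and \emph{tail} $(c_1,\ldots,c_t)$. As $t$ is even, $b=\lfloor (ga-y)/h\rfloor$. Therefore
\begin{equation}\label{eq:sizes}
\frac af-2<b\leq fa,\qquad 1\leq c_i\leq f,\qquad t=O(\log f).
\end{equation}
The head is non-negative, and it is positive if $a\geq2f$. If it is zero, then $t\geq2$.

\begin{lem}\label{lem:step}
There is a state $H'$, with entries $g',y',h'$, such that $H\,A(a)=A(B)\,H'$. It satisfies $y'/h'=[0;c_t,\ldots,c_1]$, which means $0$ if $t=0$. The tail of $B$ and the state $H'$ depend only on $H$ and $a\bmod f$.
\end{lem}

\begin{proof}
The matrix $HA(a)$ has first column $(ga-y,h)^T$ and second row $(h,0)$. Its first column is $g'$ times that of $A(B)$, where $g'=\gcd(ga-y,h)$. Since $\det A(B)=\det A(a)=-1$, the integer matrix $H'=A(B)^{-1}HA(a)$ has determinant $f$ and first column $(g',0)^T$. Write its second column as $(-y',h')^T$.

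Let $(Q,Q')$ be the second row of $A(B)$. Comparing lower right entries gives $-Qy'+Q'h'=0$. Hence $y'/h'=Q'/Q=[0;c_t,\ldots,c_1]$, which lies in $[0,1)$ because $t$ is even. Finally, replacing $a$ by $a+f$ adds the integer $g^2$ to $(ga-y)/h$. This changes neither the tail nor $g'$.
\end{proof}

Now let $\xi=[a_0;a_1,\ldots]$, where $a_j\geq f$ for all $j$ and $a_j\geq2f$ for infinitely many $j$. Starting from $H_0=\diag(f,1)$, the lemma defines blocks $B_j$ and states $H_j$, with entries $g_j,y_j,h_j$, by $H_jA(a_j)=A(B_j)H_{j+1}$. Thus
\begin{equation}\label{eq:run}
H_0\,A(a_0,\ldots,a_{j-1})=A(B_0)\cdots A(B_{j-1})\,H_j .
\end{equation}
The concatenation $B_0B_1\cdots$ begins with $fa_0>0$, and every zero in it is followed by at least two positive terms. So the triples $x,0,z$ of consecutive terms are disjoint. To \emph{contract} the sequence is to replace each such triple by the single term $x+z$.

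\begin{lem}\label{lem:run}
\begin{enumerate}
\item[(a)] The partial quotients of $f\xi$ are obtained by contracting $B_0B_1\cdots$.
\item[(b)] We have $g_j=\gcd(f,q_{j-1})$, where $q_i$ are the denominators of the convergents of $\xi$. If $g_j=1$, then $y_j\equiv-q_{j-2}/q_{j-1}\pmod f$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By (\ref{eq:run}), $f\xi=A(B_0)\cdots A(B_{j-1})(H_j\xi_j)$. By (\ref{eq:zero}), contraction does not change the matrix product. If $a_j\geq2f$, then $H_j\xi_j>1$, so the contraction of $B_0\cdots B_{j-1}$ is an initial segment of the expansion of $f\xi$.

(b) By (\ref{eq:run}), the rows of $H_j$ generate the same lattice as $f\cdot(p_{j-1},p_{j-2})$ and $(q_{j-1},q_{j-2})$. This lattice is $f\Z^2+\Z\cdot(q_{j-1},q_{j-2})$. Its first coordinates give the value of $g_j$. If $g_j=1$, then $(1,-y_j)$ is congruent to a multiple of $(q_{j-1},q_{j-2})$ modulo $f$.
\end{proof}

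\section{Counting with periods}

In this section we prove the main result.

\begin{thm}\label{thm:main}
Given a formula $\varphi$, one can compute in deterministic polynomial time positive non-squares $D,D'$ and a positive integer $v$ such that
$$\ell(D')-\ell(D)=4\cdot\#\varphi,$$
and $v$ occurs exactly $2\cdot\#\varphi$ times among $e_0(D'),\ldots,e_{\ell(D')}(D')$.
\end{thm}

\begin{cor}\label{cor:main}
The function $\ell$ is $\SP$-hard and belongs to $\FP^{\SP}$. Deciding, for given $D$ and $v$, whether $v$ is a partial quotient of $\sqrt D$ is $\NP$-complete.
\end{cor}

\begin{proof}
The theorem gives both hardness statements. By (F1), $\ell(D)$ is the number of pairs $(P,Q)$ in Proposition \ref{prop:NP}, so (C1) applies. If $v\neq\lfloor\sqrt D\rfloor$, an occurrence of $v$ is certified by such a pair with $\lfloor(P+\sqrt D)/Q\rfloor=v$.
\end{proof}

The idea of the construction is as follows. We take $\sqrt D=f\sqrt d$, where $\sqrt d$ has a period of length twelve. Each repetition of this period contributes twelve blocks to the expansion of $\sqrt D$, and the $k$-th repetition tests whether $k$ codes a satisfying assignment. If it does, one of the heads is zero, and its contraction shortens the expansion by two. The symmetry of the period causes every test to be made twice. We have no control over the lengths of the tails. But the tails depend only on residues modulo $f$, so they can be cancelled against those of a second number $\sqrt{D'}$, which has the same residues and no zero heads.

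There are three steps. In Subsection \ref{sect:code} we code $\varphi$ by a geometric progression modulo $f$. In Subsection \ref{sect:twelve} we make the states follow this progression, and in Subsection \ref{sect:two} we choose $D$ and $D'$.

\subsection{A geometric progression that lists the solutions}\label{sect:code}
Let $x_1,\ldots,x_s$ be the variables of $\varphi$, and let $r_1<\cdots<r_s$ be the first $s$ odd primes. An integer $k$ determines the assignment $\sigma_k$ in which $x_i$ is true if and only if $k\equiv1\pmod{r_i}$. The \emph{modulus} of a clause is the product of the primes $r_i$ that belong to its variables. It is polynomially bounded in $s$.

\begin{lem}\label{lem:code}
From $\varphi$ one can compute in polynomial time an odd $f\geq3$, integers $u,\beta$ coprime to $f$, and an integer $0\leq T<f$ with the following properties. Let $u_k=u\beta^{2k}\bmod f$, and let $R$ be the order of $\beta^2$ modulo $f$. Then
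$$\bigl|\{k:\ 0\leq k<R,\ u_k>T\}\bigr|=\#\varphi .$$
Moreover, $R$ divides $r_1\cdots r_s$, and $R=r_1\cdots r_s$ if $\varphi$ is satisfiable.
\end{lem}

\begin{proof}
Consider the following conditions on an integer $k$: for each $i$, the condition $k\bmod r_i\in\{0,1\}$, and for each clause, the condition that $\sigma_k$ satisfies it. Each condition depends only on $k\bmod\pi$, where $\pi$ is $r_i$ or the modulus of the clause. Let $\nu(k)$ be the number of conditions that $k$ violates. By the Chinese remainder theorem, $\nu$ has exactly $\#\varphi$ zeros modulo $r_1\cdots r_s$.

Let $\beta$ be the least power of two such that $\beta^2-2$ is at least the number of conditions, and put
$$\rho=\sum_{k\geq0}\nu(k)\beta^{-2k-2}.$$
Then $0<\rho<1$, since $\nu(2)>0$, and the numbers $\nu(k)$ are the digits of $\rho$ in base $\beta^2$. A condition with period $\pi$ contributes to $\rho$ the amount $\sum\beta^{2(\pi-1-k)}/(\beta^{2\pi}-1)$, summed over the $k\in[0,\pi)$ that violate it. So $\rho$ is a rational number with odd denominator, and it can be computed in polynomial time.

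Write $1-\rho=u/f$ in lowest terms, and put $T=\lfloor f(1-\beta^{-2})\rfloor$. The fractional part of $\beta^{2k}\rho$ is $1-u_k/f$. It is smaller than $\beta^{-2}$ if and only if $\nu(k)=0$. Thus
$$u_k>T\iff\nu(k)=0 .$$
The order $R$ is the least period of the digit sequence $\nu$, so it divides $r_1\cdots r_s$. If $\varphi$ is unsatisfiable, we are done. Otherwise let $\nu(k)=0$. If some $r_i$ did not divide $R$, then some $k+jR$ would be a zero of $\nu$ congruent to $2$ modulo $r_i$, which is impossible. Hence $R=r_1\cdots r_s$, and the count follows.
\end{proof}

\subsection{A period of length twelve}\label{sect:twelve}
In this subsection $f\geq3$ is any odd integer, $u$ and $\beta$ are any integers coprime to $f$, and $0\leq T<f$. We put $u_k=u\beta^{2k}\bmod f$ for all $k\in\Z$. Congruences are modulo $f$. Consider
\begin{equation}\label{eq:xi}
\xi=[a_0;\overline{a_1,a_2,a_3,a_4,a_5,a_6,a_5,a_4,a_3,a_2,a_1,2a_0}],
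\end{equation}
where $a_2\geq f$, the other six parameters are at least $2f$, and
\begin{gather}
a_1\equiv-\frac1u,\quad a_2\equiv T,\quad a_3\equiv0,\quad a_4\equiv-T,\quad a_5\equiv\frac\beta u,\quad a_6\equiv-\frac u\beta,\label{eq:res}\\
2a_0\equiv u.\label{eq:res0}
\end{gather}
We keep writing $a_j$ for the $j$-th partial quotient of $\xi$, so that $a_9=a_3$, $a_{10}=a_2$ and $a_{12}=2a_0$. Let $B_j$ and $H_j$ be the blocks and states of $\xi$.

\begin{lem}\label{lem:twelve}
Write $a_2=Mf+T$. For every $k\geq0$:
\begin{enumerate}
\item[(a)] $H_{12k}=H_0$ if and only if $\beta^{2k}\equiv1$.
\item[(b)] The head of $B_{12k+2}$ is $M-1$ if $u_k>T$, and $M$ otherwise. The head of $B_{12k+10}$ is $M-1$ if $u_{-k-1}>T$, and $M$ otherwise.
\item[(c)] $g_{12k+3}=\gcd(f,T-u_k)$ and $g_{12k+9}=\gcd(f,T-u_{-k-1})$.
\item[(d)] $g_{12k+5}=1$ and $y_{12k+5}\equiv1/u_k$.
\end{enumerate}
\end{lem}

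\begin{proof}
By (\ref{eq:zero}), both $A(a_2,a_3,a_4)$ and $A(a_4,a_3,a_2)$ are congruent to $J$. Hence (\ref{eq:diag}) gives
\begin{equation}\label{eq:middle}
A(a_2,\ldots,a_{10})\equiv J\diag\Bigl(\frac\beta u,-\frac u\beta\Bigr)J=\diag\Bigl(-\frac u\beta,\frac\beta u\Bigr)
\end{equation}
and $A(a_{11},a_{12},a_{13})\equiv\diag(-1/u,u)$. The product of these two matrices is $\diag(\beta^{-1},\beta)$. Since $(q_1,q_0)=(a_1,1)$ and $(q_j,q_{j-1})=(q_{j-1},q_{j-2})A(a_j)$, we obtain
$$(q_{12k+1},q_{12k})\equiv\Bigl(-\frac{\beta^{-k}}u,\ \beta^k\Bigr),\qquad
(q_{12k+10},q_{12k+9})\equiv\Bigl(\beta^{-k-1},\ \frac{\beta^{k+1}}u\Bigr).$$
These four numbers are invertible modulo $f$, and
$$q_{12k}\equiv-u_k\,q_{12k+1},\qquad q_{12k+10}\equiv u_{-k-1}\,q_{12k+9}.$$
The recursion for the denominators now yields
\begin{align*}
q_{12k-1}&=q_{12k+1}-a_1q_{12k}\equiv(1-\beta^{2k})\,q_{12k+1},\\
q_{12k+2}&=a_2q_{12k+1}+q_{12k}\equiv(T-u_k)\,q_{12k+1},\\
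q_{12k+8}&=q_{12k+10}-a_2q_{12k+9}\equiv(u_{-k-1}-T)\,q_{12k+9},
\end{align*}
and also $(q_{12k+4},q_{12k+3})\equiv(q_{12k},q_{12k+1})$. The only state with $g=f$ is $H_0$. So (a), (c) and (d) follow from Lemma \ref{lem:run}(b).

The same lemma gives $g_{12k+2}=g_{12k+10}=1$, $y_{12k+2}=u_k$ and $y_{12k+10}=(T-u_{-k-1})\bmod f$. At each of these two positions $j$, the head is $\lfloor(Mf+T-y_j)/f\rfloor$. This is $M-1$ if $y_j>T$, and $M$ otherwise. Finally, for $0\leq z<f$ we have $(T-z)\bmod f>T$ if and only if $z>T$. This proves (b).
\end{proof}

The word $a_1,\ldots,a_{11}$ is a palindrome, so its matrix is symmetric. We write
$$A(a_1,\ldots,a_{11})=\mat YZZX .$$
Since $\xi_{12}=a_0+\xi$, we have $\xi-a_0=1/\xi_1=\bigl(Z(\xi+a_0)+X\bigr)/\bigl(Y(\xi+a_0)+Z\bigr)$. Therefore
\begin{equation}\label{eq:square}
\xi^2=a_0^2+\frac{2a_0Z+X}{Y}.
\end{equation}
Multiplying (\ref{eq:middle}) by $A(a_1)$ on both sides shows that
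\begin{equation}\label{eq:ZX}
Z\equiv\frac1\beta,\qquad X\equiv-\frac u\beta .
\end{equation}
Note that $X,Y,Z$ do not involve $a_0$, and that (\ref{eq:ZX}) uses only (\ref{eq:res}).

\subsection{Two square roots}\label{sect:two}
We now prove Theorem \ref{thm:main}. Take $f,u,\beta,T,R$ from Lemma \ref{lem:code}. The following construction is carried out twice, for $M=1$ and for $M=f+2$.

Put $a_2=Mf+T$. As $f$ is odd, we can choose $a_1,a_3,a_4,a_5,a_6$ in $[4f^2,4f^2+2f)$ so that (\ref{eq:res}) holds, the numbers $a_1$, $a_3$ and $a_2+a_4$ are even, and $a_5$, $a_6$ are odd. Then
$$A(a_1,\ldots,a_{11})\equiv J\cdot J\cdot A(1,1,1)\cdot J\cdot J=\mat3221\pmod2,$$
so $Y$ is odd. The number $Z$ is coprime to $Y$ because $YX-Z^2=-1$, and to $f$ by (\ref{eq:ZX}). Hence we can compute $a_0\in[6f^4,6f^4+fY)$ with
$$2a_0Z+X\equiv0\pmod{fY}.$$
By (\ref{eq:ZX}), this implies (\ref{eq:res0}). By (\ref{eq:square}), $d=\xi^2$ is an integer. It is not a square, as $\xi$ is irrational, and $\ell(d)=12$, as $2a_0$ exceeds $a_1,\ldots,a_{11}$. We put
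$$D_M=f^2d,\qquad D=D_1,\qquad D'=D_{f+2},\qquad v=f+1 .$$
All of this takes polynomial time.

\medskip

First we locate the end of the period of $\sqrt{D_M}=f\xi$. The solutions $(x,y)$ of $x^2-D_My^2=\pm1$ correspond to the solutions $(x,fy)$ of the same equation for $d$. By (F2), the positive solutions for $d$ are the pairs $(p_{12k-1},q_{12k-1})$ formed from the convergents of $\xi$. By Lemmas \ref{lem:run}(b) and \ref{lem:twelve}(a), $f$ divides $q_{12k-1}$ if and only if $R$ divides $k$. So the least positive solution for $D_M$ is $(p_{12R-1},\,q_{12R-1}/f)$.

Since $H_{12R}=H_0$, equation (\ref{eq:run}) shows that this pair is the first column of the matrix $A(B_0)\cdots A(B_{12R-1})$. It is thus the convergent of $\sqrt{D_M}$ determined by the contraction of $B_0\cdots B_{12R-1}$. By (F2) for $D_M$, this contraction has exactly $\ell(D_M)$ terms. Consequently
\begin{equation}\label{eq:length}
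\ell(D_M)=L-2\cdot\bigl|\{j<12R:\ B_j\text{ has head }0\}\bigr|,
\end{equation}
where $L$ is the total length of $B_0,\ldots,B_{12R-1}$. The residues of all $a_j$ modulo $f$ are the same for the two values of $M$. By Lemma \ref{lem:step}, so is $L$.

\medskip

Next we look at the heads. Call $j$ a \emph{test position} if $j\equiv2$ or $10\pmod{12}$. From (\ref{eq:sizes}) and $f\geq3$ we get the following bounds on the head $b_j$ of $B_j$ at the other positions:
\begin{equation}\label{eq:heads}
b_j>5f^3\quad\text{if }12\mid j,\qquad\qquad 2f<b_j<5f^3\quad\text{otherwise}.
\end{equation}
When $k$ runs from $0$ to $R-1$, both $k$ and $-k-1$ run over all residues modulo $R$. By Lemmas \ref{lem:code} and \ref{lem:twelve}(b), exactly $2\cdot\#\varphi$ test positions $j<12R$ have head $M-1$, and the remaining ones have head $M$.

For $M=1$, equation (\ref{eq:length}) therefore gives $\ell(D)=L-4\cdot\#\varphi$. For $M=f+2$ no head is zero, so $\ell(D')=L$ and nothing is contracted. In this case all terms of the tails are at most $f$, and the heads in (\ref{eq:heads}), which include $e_{\ell(D')}(D')=b_{12R}$, exceed $2f$. So $v=f+1$ occurs only as a head $M-1$ at a test position, which happens $2\cdot\#\varphi$ times. This proves Theorem \ref{thm:main}. \qed

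\section{Partial information about the period}

\subsection{Residues of the length}
Besides the regulator $\Reg(D)$, we need some standard facts about the numbers $\alpha_n=p_{n-1}+q_{n-1}\sqrt D$ formed from the convergents of $\sqrt D$ (see \cite{Per54,JW09}). We have $\Reg(D)=\log\alpha_\ell$, and the norm of $\alpha_n$ is $(-1)^nQ_n$. Further,
\begin{equation}\label{eq:alpha}
\alpha_n<\alpha_{n+1}<2\sqrt D\,\alpha_n,\qquad \alpha_{n+2}>2\alpha_n,\qquad \alpha_n\alpha_{\ell-n}=Q_n\alpha_\ell\quad(0\leq n\leq\ell).
\end{equation}
The midpoint $n_0=\lfloor\ell/2\rfloor$ is the least $n\geq0$ with $P_n=P_{n+1}$ or $Q_n=Q_{n+1}$, and $\ell$ is odd if and only if $Q_{n_0}=Q_{n_0+1}$. We use two known algorithms.

\begin{itemize}
\item[(A1)] A quantum computer finds $\Reg(D)$ to within $1$ in polynomial time, with bounded error probability \cite{Hal07}.
\item[(A2)] There is an absolute constant $C$ with the following property. Given $D$ and an integer $x\geq0$, one can compute in deterministic polynomial time $P_n$, $Q_n$ and a representation of $\alpha_n$ as a product of powers of explicitly written elements of $\mathbb Q(\sqrt D)$, for some $n$ with $|\log\alpha_n-x|\leq C\log D$. This is the infrastructure method with compact representations; see \cite{BTW95} and \cite[Chapters 11 and 12]{JW09}.
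\end{itemize}

Algorithm (A2) does not give $n$. It does give the parity of $n$, because the sign of the norm can be read from the product.

\begin{thm}\label{thm:mod}
Fix $m\geq1$. If $m$ divides $4$, then $\ell(D)\bmod m$ is computable in quantum polynomial time. Otherwise, computing it is $\NP$-hard under randomized reductions.
\end{thm}

\begin{proof}
If $m\nmid4$, the residues of $\ell(D)$ and $\ell(D')$ in Theorem \ref{thm:main} distinguish $\#\varphi=0$ from $\#\varphi=1$, and (C2) applies.

It remains to compute $\ell\bmod4$. By (\ref{eq:alpha}), $|2\log\alpha_{n_0}-\Reg(D)|\leq\log(2\sqrt D)$. So (A1) gives an integer $x$ such that
$$\log\alpha_{n_0}-O(\log D)\leq x\leq\log\alpha_{n_0}-C\log D .$$
Apply (A2) to $x$, or take $n=0$ if $x<0$. We obtain $P_n$, $Q_n$ and the parity of $n$ for some $n\leq n_0$, and $n_0-n=O(\log D)$ by (\ref{eq:alpha}). We continue the expansion from $\theta_n$ until the midpoint is recognized. This gives the parities of $n_0$ and of $\ell$, which together determine $\ell\bmod 4$.
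\end{proof}

\subsection{A single partial quotient}

\begin{thm}\label{thm:nth}
The function $(D,n)\mapsto e_n(D)$ is $\SP$-hard.
\end{thm}

\begin{proof}
Given $\varphi$, we use the notation of Subsection \ref{sect:two}. Since $R$ divides $r_1\cdots r_s$, we can compute it by modular exponentiation. If $R\neq r_1\cdots r_s$, then $\#\varphi=0$. So assume $R=r_1\cdots r_s$. It suffices to compute $\ell(D_M)$, for both values of $M$, with an oracle for partial quotients.

Call the contraction of $B_{12k}\cdots B_{12k+11}$ the $k$-th \emph{segment} of the expansion of $\sqrt{D_M}$. Let $\kappa(n)$ be the number of the segment that contains position $n$. By (\ref{eq:sizes}), segments have length at most some $\Lambda=O(\log f)$. We have seen that $\ell(D_M)$ is the least $n$ with $\kappa(n)\geq R$. In particular, $\ell(D_M)\leq\Lambda R$.

We first show how to compute $\kappa(n)\bmod R$. If the head of $B_j$ is zero, then $y_j>0$, so $B_{j-1}$ has a non-empty tail by Lemma \ref{lem:step}. Thus a contraction always adds two terms of tails, and the sum is at most $2f$. The heads at test positions are also at most $2f$. By (\ref{eq:heads}), the partial quotients above $5f^3$ are therefore exactly the first terms of the segments. Those above $2f$ are exactly the heads at positions that are not test positions.

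Hence $O(\Lambda)$ queries around $n$ reveal the whole segment number $k=\kappa(n)$. Its fourth and fifth terms above $2f$ are the heads of $B_{12k+4}$ and $B_{12k+5}$, and the terms between them form the tail of $B_{12k+4}$. By Lemmas \ref{lem:step} and \ref{lem:twelve}(d), this tail gives $u_k$, and so $z=\beta^{2k}\bmod f$. For each $i$, the residue $k\bmod r_i$ is the unique $e\in[0,r_i)$ with $z^{R/r_i}\equiv\beta^{2eR/r_i}\pmod f$. We find it by trial, and so obtain $k\bmod R$.

Now $\kappa(0)=0$ and $0\leq\kappa(n+1)-\kappa(n)\leq1$. So if $\kappa(n)$ is known and $n\leq n'<n+R$, then $\kappa(n')\bmod R$ determines $\kappa(n')$. We compute $\kappa$ at $0,\ R-1,\ 2(R-1),\ldots$ until the value is at least $R$, which takes $O(\Lambda)$ steps. Bisection of the last interval then finds $\ell(D_M)$.
\end{proof}

\section{The minimum of an indefinite binary form}\label{sect:min}

Let $F$ be an integral binary quadratic form whose discriminant $\Delta$ is a positive non-square. Its \emph{minimum} $\mu(F)$ is the least value of $|F|$ on $\Z^2\setminus\{0\}$. Extend the period of the continued fraction of a root of $F(x,1)$ to a periodic sequence $(e_n)_{n\in\Z}$. Markov's formula \cite[Chapter 1]{CF89} states that
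\begin{equation}\label{eq:markov}
\frac{\sqrt\Delta}{\mu(F)}=\max_n\bigl([e_n;e_{n+1},\ldots]+[0;e_{n-1},e_{n-2},\ldots]\bigr).
\end{equation}
In particular, $1\leq\mu(F)<\sqrt\Delta$. The following theorem is therefore optimal up to the value of the exponent.

\begin{thm}\label{thm:min}
There is $\delta>0$ such that the following problem is $\NP$-hard. Given a form $F=Ux^2-Vy^2$, with $U,V>0$ and $UV$ not a square, and an integer $K\geq0$, distinguish $\mu(F)\leq K$ from $\mu(F)>K\cdot(UV)^\delta$. Deciding whether $\mu(F)\leq K$ is $\NP$-complete.
\end{thm}

\begin{proof}
For membership in $\NP$, guess a nonzero value of absolute value at most $K$ and use (C4).

For hardness, let $\varphi$ be an instance of (C3) with $m$ clauses. After repeating all clauses equally often, we may assume $m\geq\eta^{-2}$. We use $r_i$ and $\sigma_k$ from Subsection \ref{sect:code}. An assignment of $0$ and $1$ to the variables of one clause, read as residues modulo the corresponding primes, gives a residue class modulo the modulus of that clause. List the classes that come from the satisfying assignments of the individual clauses as
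\begin{equation}\label{eq:classes}
k\equiv k_i\pmod{\pi_i},\qquad i=1,\ldots,I,
\end{equation}
where $I\leq7m$. An integer $k$ satisfies at most one of the congruences that come from a given clause, and if it does, then $\sigma_k$ satisfies the clause. So if $\varphi$ is satisfiable, some $k$ satisfies $m$ congruences. In the other case of (C3), every $k$ satisfies at most $(1-\eta)m$ of them.

Let $w$ be the least prime larger than $I$ and $r_s$. Let $w_i$ be the least prime with $w_i\equiv1\pmod{\pi_i}$ and $w_i\equiv i\pmod w$. These primes are odd and distinct. By Linnik's theorem \cite{Lin44}, the least prime in an invertible residue class is bounded by a fixed power of the modulus, so the $w_i$ are polynomially bounded. Put $N=(\max_iw_i)^{\lceil1/\eta\rceil}$, and let $f_i$ be the least power of $w_i$ that is at least $N$. Then
$$N\leq f_i\leq N^{1+\eta},\qquad f:=\prod_if_i\leq N^{14m}.$$
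Find by trial an integer of order $\pi_i$ modulo $w_i$, and let $\beta_i$ be its $f_i$-th power modulo $f_i$. Then $\beta_i$ has order $\pi_i$ both modulo $w_i$ and modulo $f_i$. The same holds for $\beta_i^2$, as $\pi_i$ is odd. Let $u=1$, and choose $\beta,T\in[0,f)$ with $\beta\equiv\beta_i$ and $T\equiv\beta_i^{2k_i}\pmod{f_i}$ for all $i$.

With these choices, $\gcd(f,T-u_k)$ is the product of those $f_i$ for which $k$ satisfies the $i$-th congruence in (\ref{eq:classes}). Let $G$ be its maximum over $k$. In the two cases of (C3) we have, respectively,
\begin{equation}\label{eq:gap}
G\geq N^m\qquad\text{and}\qquad G\leq N^{(1-\eta^2)m}.
\end{equation}

Define $\xi$ by (\ref{eq:xi}), where $a_3=f^5$ and $a_0,a_1,a_2,a_4,a_5,a_6\in[2f,3f)$ satisfy (\ref{eq:res}) and (\ref{eq:res0}). This time $\xi^2$ need not be an integer. Put
$$U=Y,\qquad V=f^2(a_0^2Y+2a_0Z+X),\qquad F=Ux^2-Vy^2 .$$
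By (\ref{eq:square}), the irrational number $f\xi$ is a root of $F(x,1)$. The numbers $X,Y,Z$ are at most $\prod_{j=1}^{11}(a_j+1)\leq(3f)^9(f^5+1)^2\leq f^{29}$. Hence $V\leq f^{35}$ and
$$UV\leq f^{64}\leq N^{896m}.$$

No head is zero, so the partial quotients of $f\xi$ are the terms of the blocks. For $j\equiv3$ or $9\pmod{12}$, the head of $B_j$ is $g_j^2f^4$ or $g_j^2f^4-1$. All other terms are less than $6f^2$ by (\ref{eq:sizes}), and $6f^2<f^4-1$. By Lemma \ref{lem:twelve}(c), the largest $g_j$ at these positions is $G$, and it occurs infinitely often. So the largest partial quotient in the period of $f\xi$ is $G^2f^4$ or $G^2f^4-1$. The right side of (\ref{eq:markov}) exceeds it by less than $2$, and so lies strictly between $G^2f^4/2$ and $2G^2f^4$. As $\Delta=4UV$, we get
$$\frac{\sqrt{UV}}{G^2f^4}<\mu(F)<\frac{4\sqrt{UV}}{G^2f^4}.$$

Put $K=\lfloor4\sqrt{UV}/(N^{2m}f^4)\rfloor$. In the first case of (\ref{eq:gap}) we have $\mu(F)\leq K$. In the second case, since $N^{\eta^2m}\geq N\geq4$,
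$$\mu(F)>\tfrac14KN^{2\eta^2m}\geq KN^{\eta^2m}\geq K\cdot(UV)^{\eta^2/896}.$$
The reduction is deterministic and runs in polynomial time, so we can take $\delta=\eta^2/896$.
\end{proof}

\begin{rmk}
The quantity in (\ref{eq:markov}) is the Lagrange constant of the root $\theta$, that is, the upper limit of $1/(q\,\|q\theta\|)$, where $\|\cdot\|$ is the distance to the nearest integer. So the Lagrange constant of $\sqrt{V/U}$ is also $\NP$-hard to approximate within a fixed power of $UV$.
\end{rmk}

\section{Open problems}

Our numbers $D$ have a large square factor, and the field $\mathbb Q(\sqrt D)$ varies with the formula. Does $\ell(D)$ remain $\SP$-hard for squarefree $D$? Is $n\mapsto\ell(2n^2)$ hard?

Does Theorem \ref{thm:min} hold for every $\delta<1/2$?

\begin{thebibliography}{ALMSS98}

\bibitem[ALMSS98]{ALMSS98} S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy, \emph{Proof verification and the hardness of approximation problems}, J. ACM \textbf{45} (1998), 501--555.

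\bibitem[BGM24]{BGM24} F. Battistoni, L. Greni\'e, and G. Molteni, \emph{The first and second moment for the length of the period of the continued fraction expansion for $\sqrt d$}, arXiv:2401.13118.

\bibitem[BTW95]{BTW95} J. Buchmann, C. Thiel, and H. C. Williams, \emph{Short representation of quadratic integers}, Computational Algebra and Number Theory (Sydney, 1992), Kluwer, 1995, 159--185.

\bibitem[CF89]{CF89} T. W. Cusick and M. E. Flahive, \emph{The Markoff and Lagrange spectra}, Amer. Math. Soc., 1989.

\bibitem[Coh74]{Coh74} H. Cohen, \emph{Multiplication par un entier d'une fraction continue p\'eriodique}, Acta Arith. \textbf{26} (1974), 129--148.

\bibitem[Coh77]{Coh77} J. H. E. Cohn, \emph{The length of the period of the simple continued fraction of $d^{1/2}$}, Pacific J. Math. \textbf{71} (1977), 21--32.

\bibitem[Cus78]{Cus78} T. W. Cusick, \emph{Integer multiples of periodic continued fractions}, Pacific J. Math. \textbf{78} (1978), 47--60.

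\bibitem[Fri88]{Fri88} C. Friesen, \emph{On continued fractions of given period}, Proc. Amer. Math. Soc. \textbf{103} (1988), 9--14.

\bibitem[GP17]{GP17} P. Glivick\'y and P. Pudl\'ak, \emph{A wild model of linear arithmetic and discretely ordered modules}, Math. Log. Q. \textbf{63} (2017), 501--508.

\bibitem[Hal47]{Hall47} M. Hall, Jr., \emph{On the sum and product of continued fractions}, Ann. of Math. \textbf{48} (1947), 966--993.

\bibitem[Hal07]{Hal07} S. Hallgren, \emph{Polynomial-time quantum algorithms for Pell's equation and the principal ideal problem}, J. ACM \textbf{54} (2007), no. 1, 1--19.

\bibitem[JW09]{JW09} M. J. Jacobson, Jr. and H. C. Williams, \emph{Solving the Pell equation}, Springer, 2009.

\bibitem[Lag80a]{Lag80a} J. C. Lagarias, \emph{Worst-case complexity bounds for algorithms in the theory of integral quadratic forms}, J. Algorithms \textbf{1} (1980), 142--186.

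\bibitem[Lag80b]{Lag80b} J. C. Lagarias, \emph{On the computational complexity of determining the solvability or unsolvability of the equation $X^2-DY^2=-1$}, Trans. Amer. Math. Soc. \textbf{260} (1980), 485--508.

\bibitem[Lag06]{Lag06} J. C. Lagarias, \emph{Succinct certificates for solutions to binary quadratic Diophantine equations}, arXiv:math/0611209; preliminary version in Proc. 20th FOCS, 1979.

\bibitem[Len82]{Len82} H. W. Lenstra, Jr., \emph{On the calculation of regulators and class numbers of quadratic fields}, Journ\'ees Arithm\'etiques 1980, Cambridge Univ. Press, 1982, 123--150.

\bibitem[Len02]{Len02} H. W. Lenstra, Jr., \emph{Solving the Pell equation}, Notices Amer. Math. Soc. \textbf{49} (2002), 182--192.

\bibitem[Lin44]{Lin44} Yu. V. Linnik, \emph{On the least prime in an arithmetic progression I, II}, Mat. Sbornik \textbf{15} (1944), 139--178 and 347--368.

\bibitem[MA78]{MA78} K. L. Manders and L. Adleman, \emph{NP-complete decision problems for binary quadratics}, J. Comput. System Sci. \textbf{16} (1978), 168--184.

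\bibitem[NP17]{NP17} D. Nguyen and I. Pak, \emph{Short Presburger arithmetic is hard}, Proc. 58th FOCS, 2017, 37--48.

\bibitem[Per54]{Per54} O. Perron, \emph{Die Lehre von den Kettenbr\"uchen}, Band I, 3rd ed., Teubner, 1954.

\bibitem[Ran73]{Ran73} G. N. Raney, \emph{On continued fractions and finite automata}, Math. Ann. \textbf{206} (1973), 265--283.

\bibitem[Sha72]{Sha72} D. Shanks, \emph{The infrastructure of a real quadratic field and its applications}, Proc. Number Theory Conference (Boulder, 1972), 217--224.

\bibitem[SM73]{SM73} L. J. Stockmeyer and A. R. Meyer, \emph{Word problems requiring exponential time}, Proc. 5th STOC, 1973, 1--9.

\bibitem[SSW76]{SSW76} R. G. Stanton, C. Sudler, Jr., and H. C. Williams, \emph{An upper bound for the period of the simple continued fraction for $\sqrt D$}, Pacific J. Math. \textbf{67} (1976), 525--536.

\bibitem[TW92]{TW92} S. Toda and O. Watanabe, \emph{Polynomial-time 1-Turing reductions from \#PH to \#P}, Theoret. Comput. Sci. \textbf{100} (1992), 205--221.

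\bibitem[Val79]{Val79} L. G. Valiant, \emph{The complexity of computing the permanent}, Theoret. Comput. Sci. \textbf{8} (1979), 189--201.

\bibitem[VV86]{VV86} L. G. Valiant and V. V. Vazirani, \emph{NP is as easy as detecting unique solutions}, Theoret. Comput. Sci. \textbf{47} (1986), 85--93.

\bibitem[Wil81]{Wil81} H. C. Williams, \emph{A numerical investigation into the length of the period of the continued fraction expansion of $\sqrt D$}, Math. Comp. \textbf{36} (1981), 593--601.

\end{thebibliography}

\end{document}
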